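\documentclass[11pt]{amsart}
\usepackage[margin=1.2in, centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A translation-invariant subspace of $C(\bT)$ without a basis}
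\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{46B15, 43A46 (primary), 46B28, 46B09 (secondary)}

\begin{abstract}
We show that a closed translation-invariant subspace of $C(\bT)$ need not have a Schauder basis. Our example even fails the $\pi$-property, so it has no finite-dimensional decomposition, although the Fej\'er means give it the commuting metric approximation property. It consists of the continuous functions whose Fourier coefficients vanish on a random set $S$. This set is a $\Lambda(p)$-set for every finite $p$, and it may have as few as $(\log N)^{2+\epsilon}$ elements below $N$. The main step is to prove that every operator on $C(\bT)$ which preserves the subspace induces an asymptotically diagonal operator on the quotient $\ell^2(S)$.
\end{abstract}
\maketitle

\section{Introduction}
For $E\subset\bZ$, let $C_E$ be the space of continuous functions on $\bT=\bR/\bZ$ whose Fourier coefficients vanish outside $E$. These are exactly the closed translation-invariant subspaces of $C(\bT)$. The corresponding subspace $L^p_E$ of $L^p(\bT)$ always has a Schauder basis when $1<p<\infty$, by the theorem of M.~Riesz. We are concerned with the basis problem in the uniform norm:
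\begin{center}
\emph{Does $C_E$ have a Schauder basis for every $E\subset\bZ$?}
\end{center}
The answer is classical when $E=\bZ$ and when $E$ is a Sidon set. For the disc algebra it is a theorem of Bo\v{c}karev \cite{Boc74}. Lusky obtained bases in $C_E$ and $L^1_E$ for further classes of sets from the following criterion.

\begin{thm}\cite{Lus96}\label{Lusky}
Let $R_n$ be finite rank operators on a Banach space $X$ which converge strongly to the identity and satisfy $R_mR_n=R_{\min(m,n)}$ for $m\ne n$. If, for some $p$, the differences $R_n-R_{n-1}$ factor uniformly through finite-dimensional $\ell^p$ spaces, then $X$ has a basis.
\end{thm}

This leaves open whether any condition on $E$ is needed, and to our knowledge no $C_E$ without a basis was known. The approximation property cannot be used to find one. Indeed, convolutions with the Fej\'er kernels are commuting finite rank contractions on $C_E$ which converge strongly to the identity, so every $C_E$ has the commuting metric approximation property. A counterexample must therefore be of the kind first found by Szarek.

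\begin{thm}\cite{Sza87}
There is a separable Banach space with the bounded approximation property and without a basis.
\end{thm}

Szarek's space is assembled from random finite-dimensional spaces, and it has a finite-dimensional decomposition. An unpublished construction of Read, reported in \cite{Cas01}, gives a space with the commuting bounded approximation property and no such decomposition. In both cases the norm is designed for the purpose, whereas for $C_E$ only the set of frequencies is at our disposal.

In another direction, $C_E$ has been studied when the complement of $E$ is thin, see Kislyakov \cite{Kis76} and Figiel, Johnson and Pe{\l}czy\'nski \cite{FJP11}. Recall from Rudin \cite{Rud60} that $S\subset\bZ$ is a \textit{$\Lambda(p)$-set}, $p>1$, if $\norm{f}_p\le C\norm{f}_1$ for all trigonometric polynomials $f$ with spectrum in $S$. Random selection is the main source of such sets beyond the Sidon sets, see \cite{Kat73,Bour89,Tal95,LQR02}. In this paper we answer the question above in the negative by taking $E$ to be the complement of a random $\Lambda(p)$-set.

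We need some definitions and notation. A Banach space $X$ has the \textit{$\pi$-property} if there is a constant $\lambda$ such that, for all $f_1,\dots,f_r\in X$ and $\epsilon>0$, some finite rank projection $P$ on $X$ satisfies $\norm{P}\le\lambda$ and $\max_i\norm{Pf_i-f_i}<\epsilon$. A space with a basis, or with a finite-dimensional decomposition, has the $\pi$-property. A set $\Gamma\subset\bZ$ is a \textit{$B_k$-set} if an equality $m_1+\dots+m_k=m_1'+\dots+m_k'$ between elements of $\Gamma$ forces $(m_i')$ to be a permutation of $(m_i)$. Scalars are complex, $e_n(x)=e^{2\pi inx}$, and $\norm{t}_\bT$ is the distance from $t$ to $\bZ$. We write $\Av_I f=|I|^{-1}\sum_{n\in I}f(n)$.

Throughout the paper, we fix $b>1$ and positive integers $(n_j)_{j\ge1}$ such that
\begin{equation}\label{1nj}
n_j/j\to\infty,\qquad n_j\le j^b\quad\text{for all large }j.
\end{equation}
Put $I_j=[2^j,2^{j+1})\cap\bZ$ and $h_j=j^{1/(b+1)}$. For a set $S$ of integers larger than $1$, put $S_j=S\cap I_j$ and $S_{\ge h}=\bigcup_{j\ge h}S_j$. The constants implied by $\lesssim$ do not depend on $j$.

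\begin{defn}\label{defrigid}
We call $S$ \textit{rigid} if it has the following three properties.
\begin{enumerate}
\item[(R1)] For all large $j$, we have $|S_j|=n_j$, and $S_{\ge j}$ is a $B_k$-set for every $k\le\sqrt j$.
\item[(R2)] $\sup_{t\in\bT}\big|\Av_{n\in S_j}e_n(t)-\Av_{n\in I_j}e_n(t)\big|\to0$ as $j\to\infty$.
\item[(R3)] $\kappa_j\to0$, where $\kappa_j$ is the supremum of
\[
\frac1{n_j}\int_\bT\sup_{x\in\bT}\bigg|\sum_{n\in F}\theta_ne_{-n}(x)e_{\varphi(n)}(y)\bigg|\,dy
\]
over all $F\subset S_j$, all injections $\varphi:F\to S_{\ge h_j}\setminus F$ and all unimodular $\theta_n$.
\end{enumerate}
\end{defn}

Property (R3) says that no large matching between elements of $S$ is implemented, even weakly, by a change of variable on $\bT$. Our first two theorems are as follows.

\begin{thm}\label{M1}
Let $S$ be rigid, let $E=\bZ\setminus S$ and let $\lambda\ge1$. Denote by $\cT_\lambda$ the set of operators $T$ on $C(\bT)$ with $\norm{T}\le\lambda$ and $T(C_E)\subset C_E$. Then
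\[
\lim_{j\to\infty}\ \sup_{T\in\cT_\lambda}\ \frac1{n_j}\sum_{n\in S_j}\ \sum_{m\in S\setminus\{n\}}|\widehat{Te_m}(n)|^2=0.
\]
\end{thm}

\begin{thm}\label{M2}
For each $j\ge1$, choose $n_j$ points uniformly at random from $I_j$, all choices being independent. The set $S$ of chosen points is almost surely rigid.
\end{thm}

They lead to the main result.

\begin{thm}\label{M3}
If $S$ is rigid, then $S$ is a $\Lambda(p)$-set for every finite $p>1$, and $C_{\bZ\setminus S}$ fails the $\pi$-property. In particular, there is a closed translation-invariant subspace of $C(\bT)$ which has neither a Schauder basis nor a finite-dimensional decomposition.
\end{thm}

\begin{cor}\label{M4}
If $S$ is rigid, then $L^1(\bT)/L^1_S$ fails the $\pi$-property, and so has no basis.
\end{cor}

\begin{remark}
(1) The proof of Theorem \ref{M3} runs as follows. A finite rank projection on $C_E$ extends to an operator $T$ on $C(\bT)$. Since $S$ is a $\Lambda(2)$-set, the quotient $C(\bT)/C_E$ is $\ell^2(S)$, and $T$ induces an operator on it which is idempotent up to a bounded Hilbert--Schmidt error. By Theorem \ref{M1}, the diagonal of $T$ is then nearly idempotent on $S_j$, and by (R2) also on $I_j$. But this diagonal is a Fourier--Stieltjes transform of bounded norm which has to pass from $1$ to $0$. We show that its dyadic averages cannot cross an irrational level.\\
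(2) We do not settle the corresponding question for the subspaces $L^1_E$. The extension step has no counterpart for subspaces of $L^1$.
\end{remark}

\begin{ex}
Let $n_j=\lceil j^{1+\epsilon}\rceil$, where $\epsilon>0$. Then $|S\cap[1,N]|\lesssim(\log N)^{2+\epsilon}$. Thus, removing polylogarithmically many positive frequencies from $C(\bT)$ can destroy every basis.
\end{ex}

\begin{ex}
For rigid $S$, the space $C_{\bZ\setminus S}$ is the kernel of a surjection from $C(\bT)$ onto a Hilbert space, and $L^1_S$ is isomorphic to a Hilbert space. In each of the two exact sequences given by Theorem \ref{M3} and Corollary \ref{M4}, two of the spaces have bases. The third has the metric approximation property and fails the $\pi$-property.
\end{ex}

Section \ref{sec:2} contains moment estimates for $B_k$-sets and the lemma on nearly idempotent transforms. Theorem \ref{M1} is proved in Section \ref{sec:3} and Theorem \ref{M2} in Section \ref{sec:4}. In Section \ref{sec:5}, we deduce Theorem \ref{M3} and Corollary \ref{M4}.

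\section{Preliminaries}\label{sec:2}
We use two known facts from Banach space theory.

\begin{lem}\label{2known}
(1) Let $X$ be a subspace of $C(\bT)$. Every finite rank operator $P:X\to C(\bT)$ extends to a finite rank operator $T$ on $C(\bT)$ with $\norm{T}\le2\norm{P}$.\\
(2) If $X^*$ has the $\pi$-property, then so does $X$.
\end{lem}
\begin{proof}
The range of $P$ lies in a subspace of $C(\bT)$ which is $2$-isomorphic to some $\ell^\infty_d$, because $C(\bT)$ is an $\mathcal L_{\infty,1+\epsilon}$-space for all $\epsilon>0$ \cite{LP68}. Hence (1) follows from the Hahn--Banach theorem, applied to each coordinate. Statement (2) is due to Johnson, Rosenthal and Zippin \cite{JRZ71}, see also \cite{Cas01}. We need it only for Corollary \ref{M4}.
\end{proof}

Let $\Gamma$ be a $B_k$-set. Consider a product of $k$ polynomials with spectrum in $\Gamma$ and $k$ conjugates of such polynomials. Its integral does not change if the characters $e_m$, $m\in\Gamma$, are replaced by independent variables $e^{i\vartheta_m}$, with $\vartheta_m$ uniform in $[0,2\pi)$. The upper bound in the next lemma goes back to \cite{Rud60}.

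\begin{lem}\label{2mom}
Let $\Gamma$ be a $B_k$-set and $f=\sum_{m\in\Gamma}c_me_m\in L^2(\bT)$. For $\eta>0$, put $\sigma=\sum_{|c_m|\le\eta}|c_m|^2$. Then
\[
k!\,(\sigma-k\eta^2)_+^k\le\norm{f}_{2k}^{2k}\le k!\,\norm{f}_2^{2k}.
\]
\end{lem}
\begin{proof}
By approximation, we may assume that $f$ is a polynomial. Then $\norm{f}_{2k}^{2k}$ is the sum over $(m_1,\dots,m_k)\in\Gamma^k$ of $\prod_i|c_{m_i}|^2$, weighted by the number of distinct rearrangements of the tuple. This weight is at most $k!$. For the lower bound, keep only the tuples with distinct entries such that $|c_{m_i}|\le\eta$ for all $i$. They have weight $k!$, and summing over one entry at a time gives a factor of at least $(\sigma-k\eta^2)_+$ at each step.
\end{proof}

\begin{lem}\label{2var}
Let $\Gamma$ be a $B_{2k}$-set, let $F$ be finite, and let $(a(n,m))_{n\in F,m\in\Gamma}$ be a matrix of norm at most $M$ from $\ell^2(\Gamma)$ to $\ell^2(F)$. The function
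\[
W=\frac1{|F|}\sum_{n\in F}\bigg|\sum_{m\in\Gamma}a(n,m)e_{-m}\bigg|^{2k}
\]
on $\bT$ satisfies $\Var W\le4k^2(2k-1)!\,M^{4k}/|F|$.
\end{lem}
\begin{proof}
By Lemma \ref{2mom}, we may assume that $\Gamma$ is finite. Since $-\Gamma$ is a $B_{2k}$-set, the first two moments of $W$ are those of
\[
\widetilde W(\vartheta)=\frac1{|F|}\sum_{n\in F}|R_n|^{2k},\qquad R_n=\sum_{m\in\Gamma}a(n,m)e^{i\vartheta_m}.
\]
Differentiating, we obtain
\[
\bigg|\frac{\partial\widetilde W}{\partial\vartheta_m}\bigg|\le\frac{2k}{|F|}\bigg|\sum_{n\in F}a(n,m)|R_n|^{2k-2}\overline{R_n}\bigg|,
\qquad\text{so}\qquad
|\nabla\widetilde W|^2\le\frac{4k^2M^2}{|F|^2}\sum_{n\in F}|R_n|^{4k-2}.
\]
The computation in Lemma \ref{2mom} gives $\bE|R_n|^{4k-2}\le(2k-1)!\,M^{4k-2}$. We conclude by the Poincar\'e inequality $\Var\widetilde W\le\bE|\nabla\widetilde W|^2$ on $(\bR/2\pi\bZ)^\Gamma$.
\end{proof}

Let $\cB_\lambda$ be the set of sequences $d(n)=\int e_n\,d\mu$, $n\in\bZ$, where $\mu$ is a complex measure on $\bT$ with $\norm{\mu}\le\lambda$. This set is closed under conjugation, and $\cB_\lambda\cdot\cB_{\lambda'}\subset\cB_{\lambda\lambda'}$. The next lemma is a local and approximate form of Helson's theorem \cite{Hel53} that idempotent transforms are eventually periodic. Its proof combines Wiener's lemma with a decomposition into large, small and uniform parts. A related argument, also based on a discrete intermediate value property, appears in Green and Konyagin \cite{GK09}.

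\begin{lem}\label{2rat}
Let $\lambda\ge1$, let $N_k\to\infty$ be integers, and let $d_k\in\cB_\lambda$ satisfy
\[
\Av_{[N_k,4N_k)}|d_k^2-d_k|^2\to0.
\]
Along some subsequence, $\Av_{[N_k,2N_k)}d_k$ and $\Av_{[2N_k,4N_k)}d_k$ converge to the same rational number.
\end{lem}
\begin{proof}
Let $\mu_k$ represent $d_k$. Divide $\bT$ into $N_k$ arcs of length $1/N_k$, and list their $|\mu_k|$-measures as $m_{k,1}\ge m_{k,2}\ge\cdots$, followed by zeros. Passing to a subsequence, we assume that $m_{k,i}\to m_i$ for every $i$. Since $\sum_im_i\le\lambda$, we can fix $r\ge1$ with $\sum_{i>r}m_i<1/100$. We can then choose $R_k\to\infty$ so slowly that $\sum_{r<i\le R_k}m_{k,i}<1/100$ for all large $k$.

We now drop the index $k$ and put $J=[N,4N)\cap\bZ$. Restricting $\mu$ to the first $r$ arcs, to the arcs with $r<i\le R$, and to the remaining arcs, we write $d=g+v+w$. Then $|v|<1/100$ everywhere. The measure $\nu$ representing $w$ satisfies $|\nu|\le\lambda/R$ on each arc. The Fej\'er kernel $\mathcal F=\sum_{|n|\le8N}(1-\frac{|n|}{8N})e_n$ satisfies $0\le\mathcal F(t)\lesssim N/(1+N^2\norm{t}_\bT^2)$. Therefore
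\[
\sum_{n\in J}|w(n)|^2\le2\iint\mathcal F(s-t)\,d|\nu|(s)\,d|\nu|(t)\lesssim\frac{\lambda^2N}{R}=o(N).
\]
Also, $\dist(z,\{0,1\})^2\le|z^2-z|$ for $z\in\bC$. Hence the set
\[
\Omega=\{n\in J:\ |w(n)|>1/100\ \text{ or }\ \dist(d(n),\{0,1\})>1/100\}
\]
has $o(N)$ elements. On $J\setminus\Omega$, we have $\dist(g,\{0,1\})\le3/100$.

Choose points $t_1,\dots,t_r$ in the first $r$ arcs, put $D=\lceil400\lambda\rceil$, and let
\[
H=\{h\in\bZ:\ 0\le h\le N/D,\ \max_i\norm{ht_i}_\bT\le1/D\}.
\]
By the pigeonhole principle, $|H|\ge N/D^{r+1}$, and for large $N$ the set $H$ contains an integer $q$ with $1\le q\le D^r$. For $n\in\bZ$ and $h\in H$,
\begin{equation}\label{2cont}
|g(n\pm h)-g(n)|\le2\pi\lambda\Big(\max_i\norm{ht_i}_\bT+\frac hN\Big)\le\frac4{100}.
\end{equation}
If $n\in J$, one of the sets $n+H$ and $n-H$ is contained in $J$. For large $k$ it is not contained in $\Omega$, because $|H|>|\Omega|$. Thus $\dist(g(n),\{0,1\})\le7/100$ for \emph{every} $n\in J$.

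Let $u(n)$ be the element of $\{0,1\}$ nearest to $g(n)$. By \eqref{2cont}, we have $u(n+q)=u(n)$ whenever $n,n+q\in J$. On $J\setminus\Omega$ we have $|d-u|\le9/100$, so $|d-u|=\dist(d,\{0,1\})$ there. Since $|d|\le\lambda$, it follows that $\Av_J|d-u|\to0$. Finally, pass to a subsequence on which $q$ and the number $p$ of ones in a period of $u$ are constant. Both averages then converge to $p/q$.
\end{proof}

\section{Properties of operators preserving $C_E$}\label{sec:3}
In this section, $S$ is rigid and $E=\bZ\setminus S$. By (R1), for each $k$ the set $S$ becomes a $B_k$-set after finitely many points are removed. Lemma \ref{2mom} then gives $\norm{f}_{2k}\lesssim_k\norm{f}_2$ for polynomials with spectrum in $S$. By H\"older's inequality, $S$ is a $\Lambda(p)$-set for every finite $p>1$.

Consider the contraction
\[
Q:C(\bT)\to\ell^2(S),\qquad Qf=(\widehat f(m))_{m\in S},
\]
whose kernel is $C_E$. Its adjoint maps $(c_m)$ to the measure $(\sum_mc_me_{-m})\,dx$, and it is bounded below because $S$ is a $\Lambda(2)$-set. Hence $Q$ is onto. We fix $K$ such that every $c\in\ell^2(S)$ has a preimage of norm at most $K\norm{c}_2$.

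Each $T\in\cT_\lambda$ induces an operator $A$ on $\ell^2(S)$ with
\begin{equation}\label{3A}
AQ=QT,\qquad\norm{A}\le M\coloneqq K\lambda.
\end{equation}
The entries of $A$ are $a(n,m)=\widehat{Te_m}(n)$, where $n,m\in S$. For $n\in S$, put
\[
r_n=\sum_{m\in S}a(n,m)e_{-m}.
\]
Then $\norm{r_n}_2\le M$, and $\widehat{Tf}(n)=\int fr_n$ for all $f\in C(\bT)$. The next lemma expresses the boundedness of $T$ in the uniform norm in terms of these functions.

\begin{lem}\label{3rho}
For each $j$, there is a function $\rho\ge0$ on $\bT$ with $\int\rho\le\lambda$ such that, for almost every $y$ and all $c\in\bC^{S_j}$,
\begin{equation}\label{3dom}
\bigg|\sum_{n\in S_j}c_nr_n(y)\bigg|\le\rho(y)\,\bigg\Vert\sum_{n\in S_j}c_ne_{-n}\bigg\Vert_\infty.
\end{equation}
In particular, $\max_{n\in S_j}|r_n|\le\rho$ almost everywhere.
\end{lem}
\begin{proof}
Let $U$ be the compact convex set of $c\in\bC^{S_j}$ with $\norm{\sum_nc_ne_{-n}}_\infty\le1$, and put $\rho(y)=\max_{c\in U}|\sum_nc_nr_n(y)|$. Suppose that $c:\bT\to U$ is continuous, and let $G_x(y)=\sum_ne_{-n}(x)c_n(y)$. Then $\norm{G_x}_\infty\le1$ for every $x$, so
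\[
\bigg|\int\sum_nc_n(y)r_n(y)\,dy\bigg|=\bigg|\sum_n\widehat{Tc_n}(n)\bigg|=\bigg|\int(TG_x)(x)\,dx\bigg|\le\lambda.
\]
The same bound holds for measurable $c:\bT\to U$, since the Fej\'er means of $c$ take values in $U$ and converge almost everywhere. Taking the supremum over such $c$ gives $\int\rho\le\lambda$.
\end{proof}

We estimate the large and the small entries of $A$ separately. In the rest of this section, all error terms are uniform in $T\in\cT_\lambda$.

\begin{prop}\label{3large}
Fix $\eta>0$. The set
\[
\cP=\{(n,m):\ n\in S_j,\ m\in S_{\ge h_j},\ m\ne n,\ |a(n,m)|>\eta\}
\]
has $o(n_j)$ elements as $j\to\infty$.
\end{prop}
\begin{proof}
The rows and columns of $A$ have norm at most $M$. Hence an integer occurs in at most $2M^2/\eta^2$ pairs of $\cP$. Choose a maximal family of pairs of $\cP$, no two of which have an integer in common. It has the form $\{(n,\varphi(n)):n\in F\}$, where $F\subset S_j$ and $\varphi:F\to S_{\ge h_j}\setminus F$ is injective. By maximality, $|\cP|\le4M^2\eta^{-2}|F|$.

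Choose unimodular $\theta_n$ such that $\theta_na(n,\varphi(n))>0$, and let
\[
\Phi(y)=\sum_{n\in F}\theta_ne_{\varphi(n)}(y)r_n(y),\qquad
G(y)=\sup_x\bigg|\sum_{n\in F}\theta_ne_{-n}(x)e_{\varphi(n)}(y)\bigg|.
\]
Then $\int\Phi\ge\eta|F|$, and $\norm{\Phi}_2\le Mn_j$ for large $j$. By \eqref{3dom}, we have $|\Phi|\le\rho G$. The Cauchy--Schwarz inequality and the definition of $\kappa_j$ give $\int|\Phi|^{1/2}\le(\lambda\kappa_jn_j)^{1/2}$. By H\"older's inequality,
\[
\eta|F|\le\int|\Phi|\le\bigg(\int|\Phi|^{1/2}\bigg)^{2/3}\bigg(\int|\Phi|^2\bigg)^{1/3}\le(\lambda M^2\kappa_j)^{1/3}n_j.
\]
The right-hand side is $o(n_j)$ by (R3).
\end{proof}

\begin{prop}\label{3small}
Fix a sufficiently large integer $k$. As $j\to\infty$,
\[
\frac1{n_j}\sum_{n\in S_j}\ \sum_{\substack{m\in S_{\ge h_j}\\|a(n,m)|\le1/k}}|a(n,m)|^2\le\frac{26\lambda^2}k+o(1).
\]
\end{prop}
\begin{proof}
By (R1), the set $\Gamma=S_{\ge4k^2}$ is both a $B_k$-set and a $B_{2k}$-set. It contains $S_{\ge h_j}$ for large $j$. Put
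\[
r_n'=\sum_{m\in\Gamma}a(n,m)e_{-m},\qquad W=\frac1{n_j}\sum_{n\in S_j}|r_n'|^{2k}.
\]
By \eqref{3A}, we have $\sum_{n\in S_j}|r_n-r_n'|^2\le M^2|S\setminus\Gamma|$ pointwise. Together with Lemma \ref{3rho}, this gives
\[
W^{1/2k}\le\rho+M|S\setminus\Gamma|^{1/2}n_j^{-1/2k}\le\rho+\lambda
\]
for large $j$. Thus $W\le(3\lambda)^{2k}$ on the set $\{\rho\le2\lambda\}$, which has measure at least $1/2$. By Lemma \ref{2var},
\begin{equation}\label{3W}
\int W\le(3\lambda)^{2k}+(2\Var W)^{1/2}=(3\lambda)^{2k}+o(1).
\end{equation}
Let $\sigma_n$ be the sum of $|a(n,m)|^2$ over the $m\in\Gamma$ with $|a(n,m)|\le1/k$, and let $\sigma=\Av_{n\in S_j}\sigma_n$. Lemma \ref{2mom} with $\eta=1/k$ and Jensen's inequality yield
\[
\int W\ge k!\,\Av_{n\in S_j}(\sigma_n-1/k)_+^k\ge k!\,(\sigma-1/k)_+^k.
\]
We compare this with \eqref{3W} and use $k!\ge(k/e)^k$. The result is $\sigma\le(1+9e\lambda^2)/k+o(1)$, which suffices since $\lambda\ge1$.
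\end{proof}

\begin{proof}[Proof of Theorem \ref{M1}]
Fix a large $k$, and divide the off-diagonal entries in the rows indexed by $S_j$ into three classes. By \eqref{1nj} and (R1), we have $|S\setminus S_{\ge h_j}|\lesssim h_j^{b+1}=j$. Hence the columns outside $S_{\ge h_j}$ contribute $O(M^2j)=o(n_j)$ to the sum of squares. In the other columns, the entries of modulus larger than $1/k$ contribute at most $M^2|\cP|=o(n_j)$, by Proposition \ref{3large}. The remaining entries contribute at most $(26\lambda^2/k+o(1))n_j$, by Proposition \ref{3small}. We let $j\to\infty$ and then $k\to\infty$.
\end{proof}

\section{Probabilistic estimates for rigid sets}\label{sec:4}
Denote the chosen points by $\gamma_\alpha$. We say that the index $\alpha$ has \textit{level} $j$ if $\gamma_\alpha$ was chosen from $I_j$. By \eqref{1nj}, the number of indices of level at most $\ell$ is $O(\ell^{b+1})$. Let $X_j\subset\bT$ be the set of the $4^j$ multiples of $4^{-j}$. If $f$ is a polynomial with spectrum in $I_j$ or in $-I_j$, then a bound on its derivative gives
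\begin{equation}\label{4net}
\norm{f}_\infty\le\max_{x\in X_j}|f(x)|+4\pi2^{-j}\sum_n|\widehat f(n)|.
\end{equation}
The first two properties follow from standard arguments about random thin sets, compare \cite{Kat73,LQR02}.

\begin{lem}\label{4R12}
Almost surely, $S$ satisfies (R1) and (R2).
\end{lem}
\begin{proof}
Consider the relations $\sum_\alpha c_\alpha\gamma_\alpha=0$ with integer coefficients in which the highest level carrying a nonzero coefficient is $\ell$, and in which $\sum_\alpha|c_\alpha|\le2\sqrt\ell$. There are $\exp(O(\sqrt\ell\log\ell))$ of them. Each holds with probability at most $2^{-\ell}$, as we see by conditioning on all the variables except one of level $\ell$ with a nonzero coefficient. By the Borel--Cantelli lemma, almost surely none of them holds once $\ell$ is large. In particular, the points of large level are distinct. After cancelling common terms, a failure of the $B_k$ property in $S_{\ge j}$ with $k\le\sqrt j$ would give such a relation with $\ell\ge j$. This proves (R1).

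By Hoeffding's inequality, the probability that the average of $e_{\gamma_\alpha}(t)$ over the indices of level $j$ differs from $\Av_{n\in I_j}e_n(t)$ by more than $\epsilon$ for some $t\in X_j$ is at most $4^{j+1}e^{-\epsilon^2n_j/4}$. This is summable because $n_j/j\to\infty$. Now (R2) follows from \eqref{4net} and (R1).
\end{proof}

For (R3), a single value of $y$ does not give a probability small enough for a union bound over all matchings. We therefore test many values of $y$ at once.

Fix $0<\epsilon<1$, and for large $j$ put
\[
L=\lceil\log^2j\rceil,\qquad k=\lfloor\epsilon^2L/4\rfloor,\qquad s=\lceil\epsilon n_j\rceil.
\]
Given $\mathbf y\in\bT^L$, $\mathbf x\in X_j^L$ and $\omega\in\{\pm1,\pm i\}^L$, define
\[
Z_{\alpha\beta}=\bigg|\frac1L\sum_{l=1}^L\omega_l\,e_{-\gamma_\alpha}(x_l)\,e_{\gamma_\beta}(y_l)\bigg|,
\]
where $\alpha$ has level $j$ and $\beta$ has level in $[h_j,j^2)$. Let $Y_j$ be the random set of those $\mathbf y\in\bT^L$ for which there are $\mathbf x$, $\omega$ and pairs $(\alpha_1,\beta_1),\dots,(\alpha_s,\beta_s)$, with all $2s$ indices distinct, such that $Z_{\alpha_i\beta_i}>\epsilon$ for every $i$.

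\begin{prop}\label{4bad}
Almost surely, the Haar measure $|Y_j|$ tends to $0$.
\end{prop}
\begin{proof}
Write $h=h_j$. Call $\mathbf y$ \textit{generic} if
\[
\norm{y_{l_1}+\dots+y_{l_k}-y_{l_1'}-\dots-y_{l_k'}}_\bT\ge2^{-h/2}
\]
whenever $(l_i')$ is not a permutation of $(l_i)$. Each such combination is uniformly distributed on $\bT$. Hence the set of non-generic $\mathbf y$ has measure at most $2L^{2k}2^{-h/2}$.

Fix a generic $\mathbf y$, and fix $\mathbf x$ and $\omega$. If $\beta$ has level at least $h$ and $\norm{t}_\bT\ge2^{-h/2}$, summing a geometric series gives $|\bE\,e_{\gamma_\beta}(t)|\le2^{-h}/\norm{t}_\bT\le2^{-h/2}$. Expanding the power, we obtain for $\alpha\ne\beta$
\[
\bE\big(Z_{\alpha\beta}^{2k}\mid\gamma_\alpha\big)\le k!\,L^{-k}+2^{-h/2}.
\]
Since $k\le\epsilon^2L/4$ and $h$ is a positive power of $j$, Markov's inequality gives
\[
\bP(Z_{\alpha\beta}>\epsilon\mid\gamma_\alpha)\le4^{-k}+\epsilon^{-2k}2^{-h/2}\le2\cdot4^{-k}
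\]
for large $j$. For $s$ pairs with distinct indices, these events are conditionally independent given $\gamma_{\alpha_1},\dots,\gamma_{\alpha_s}$. There are $O(j^{3b+2})$ pairs $(\alpha,\beta)$ in total, which is less than $2^{k-1}$ for large $j$. There are $4^{(j+1)L}$ choices of $(\mathbf x,\omega)$. Therefore
\[
\bP(\mathbf y\in Y_j)\le4^{(j+1)L}\big(2^{k-1}\cdot2\cdot4^{-k}\big)^s=4^{(j+1)L}2^{-ks}\le2^{-j}
\]
for large $j$. In the last step, we used $ks\ge\epsilon^3Ln_j/8$ and $n_j/j\to\infty$.

By Fubini's theorem, $\bE|Y_j|\le2^{-j}+2L^{2k}2^{-h_j/2}$ for large $j$. This is summable in $j$, so $\sum_j|Y_j|<\infty$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{M2}]
Fix an outcome for which Lemma \ref{4R12} holds and Proposition \ref{4bad} holds for every rational $\epsilon\in(0,1)$. We verify (R3). Let $j$ be large, let $F,\varphi,\theta$ be as in Definition \ref{defrigid}, and put
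\[
\Psi(x,y)=\sum_{n\in F}\theta_ne_{-n}(x)e_{\varphi(n)}(y),\qquad G(y)=\max_{x\in X_j}|\Psi(x,y)|.
\]
By \eqref{4net}, it is enough to prove that $\int G=o(n_j)$, uniformly in $F,\varphi,\theta$. Splitting $F$ into two parts, we may assume that $\varphi(F)$ is either contained in $S_{\ge j^2}$ or disjoint from it.

In the first case, $\varphi(F)$ is a $B_j$-set by (R1). Lemma \ref{2mom} gives
\[
\int G\le\bigg(\sum_{x\in X_j}\int|\Psi(x,y)|^{2j}\,dy\bigg)^{1/2j}\le\big(4^jj!\,n_j^j\big)^{1/2j}\le2\sqrt{jn_j}=o(n_j).
\]

In the second case, fix a rational $\epsilon\in(0,1)$. By (R1), each element of $S_{\ge h_j}$ is $\gamma_\alpha$ for a unique index $\alpha$, and we identify the two. The pairs $(n,\varphi(n))$, $n\in F$, then involve distinct indices. Given $\mathbf y\in\bT^L$, choose $x_l\in X_j$ and $\omega_l\in\{\pm1,\pm i\}$ such that $G(y_l)\le\sqrt2\operatorname{Re}(\omega_l\Psi(x_l,y_l))$. Then
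\[
\frac1L\sum_{l=1}^LG(y_l)\le\sqrt2\sum_{n\in F}Z_{n,\varphi(n)}.
\]
If $\mathbf y\notin Y_j$, fewer than $\epsilon n_j$ terms of the last sum exceed $\epsilon$, and all of them are at most $1$. The right-hand side is then at most $3\epsilon n_j$. For $\mathbf y\in Y_j$, we use $G\le n_j$. Integrating over $\bT^L$, we obtain
\[
\int G\le(3\epsilon+|Y_j|)\,n_j.
\]
The set $Y_j$ does not depend on $F,\varphi,\theta$, its measure tends to $0$, and $\epsilon$ is arbitrary. This proves (R3).
\end{proof}

\section{Existence of a space $C_E$ without a basis}\label{sec:5}
Let $S$ be rigid and $E=\bZ\setminus S$. We keep the notation $Q,K,M,A$ of Section \ref{sec:3}. For an operator $T$ on $C(\bT)$, define its diagonal by
\[
d_T(n)=\widehat{Te_n}(n),\qquad n\in\bZ.
\]
If $\norm{T}\le\lambda$, then $d_T\in\cB_\lambda$. Indeed, for every trigonometric polynomial $f$,
\[
\bigg|\sum_n\widehat f(n)d_T(n)\bigg|=\bigg|\int\big(T[f(\cdot-x)]\big)(x)\,dx\bigg|\le\lambda\norm{f}_\infty.
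\]

\begin{prop}\label{5idem}
For every $\lambda\ge1$, there is a sequence $\delta_j\to0$ such that
\[
\Av_{I_j}|d_T^2-d_T|^2\le\delta_j
\]
for all $j$ and all $T\in\cT_\lambda$ whose restriction to $C_E$ is a projection.
\end{prop}
\begin{proof}
The operator $T^2-T$ vanishes on $C_E=\ker Q$. Hence $T^2-T=VQ$, where $V:\ell^2(S)\to C(\bT)$ has norm at most $K(\lambda^2+\lambda)$. Since $Q$ is onto, \eqref{3A} gives $A^2-A=QV$. Let $(\mathbf 1_m)_{m\in S}$ be the standard basis of $\ell^2(S)$. For each $x$, the functional $c\mapsto(Vc)(x)$ has norm at most $\norm{V}$. By Bessel's inequality,
\begin{equation}\label{5HS}
\norm{A^2-A}_{\mathrm{HS}}^2\le\int\sum_{m\in S}|(V\mathbf 1_m)(x)|^2\,dx\le K^2(\lambda^2+\lambda)^2.
\end{equation}
For $n\in S$, we have $d_T(n)=a(n,n)$, and therefore
\[
d_T(n)^2-d_T(n)=(A^2-A)(n,n)-\sum_{m\in S\setminus\{n\}}a(n,m)a(m,n).
\]
The columns of $A$ have norm at most $M$. By the Cauchy--Schwarz inequality and \eqref{5HS}, for large $j$,
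\[
\Av_{S_j}|d_T^2-d_T|^2\le\frac{2K^2(\lambda^2+\lambda)^2}{n_j}+\frac{2M^2}{n_j}\sum_{n\in S_j}\sum_{m\in S\setminus\{n\}}|a(n,m)|^2.
\]
By Theorem \ref{M1}, this tends to $0$ uniformly in $T$.

Finally, the sequence $|d_T^2-d_T|^2$ belongs to $\cB_{(\lambda^2+\lambda)^2}$. Integrating (R2) against the measure which represents it, we see that its averages over $S_j$ and over $I_j$ differ by $o(1)$, again uniformly in $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{M3}]
The $\Lambda(p)$ property was proved at the beginning of Section \ref{sec:3}, and rigid sets exist by Theorem \ref{M2}. Suppose that $C_E$ has the $\pi$-property with constant $\lambda/2$, where $\lambda\ge2$.

Let $J$ be large. Choose a finite rank projection $P$ on $C_E$ with $\norm{P}\le\lambda/2$ and
\[
\norm{Pe_n-e_n}_\infty<1/100\qquad\text{for all }n\in I_J\cap E.
\]
By Lemma \ref{2known} (1), it extends to a finite rank operator $T_J\in\cT_\lambda$. Put
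\[
\tau_J(j)=\operatorname{Re}\Av_{I_j}d_{T_J}.
\]
Since $|d_{T_J}|\le\lambda$ and $|S_J|=n_J$, we have
\[
\tau_J(J)\ge\frac{99}{100}-(1+\lambda)\frac{n_J}{2^J}>\frac1{\sqrt2}.
\]
On the other hand, $T_J$ has finite rank and $e_n\to0$ weakly in $C(\bT)$. Thus $\norm{T_Je_n}_\infty\to0$ as $n\to\infty$, and $\tau_J(j)\to0$ as $j\to\infty$. It follows that there is $j(J)\ge J$ with
\begin{equation}\label{5cross}
\tau_J(j(J))\ge\frac1{\sqrt2}>\tau_J(j(J)+1).
\end{equation}
Put $N_J=2^{j(J)}$. By Proposition \ref{5idem},
\[
\Av_{[N_J,4N_J)}|d_{T_J}^2-d_{T_J}|^2\le\max(\delta_{j(J)},\delta_{j(J)+1})\to0\qquad\text{as }J\to\infty.
\]
By Lemma \ref{2rat}, along a subsequence, $\tau_J(j(J))$ and $\tau_J(j(J)+1)$ converge to the same rational number. By \eqref{5cross}, this number is $1/\sqrt2$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{M4}]
We pair $C(\bT)$ with the space $\mathcal M(\bT)$ of measures by $\int f(-x)\,d\mu(x)$. The annihilator of $C_E$ then consists of the measures with spectrum in $S$. Since $S$ is a $\Lambda(2)$-set, the Fej\'er means of such a measure are bounded in $L^2$, so the annihilator is $L^1_S$. The Lebesgue decomposition gives
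\[
C_E^*=\big(L^1(\bT)/L^1_S\big)\oplus_1\mathcal M_{\mathrm{sing}}(\bT).
\]
The space of singular measures is an $L^1$-space, so it has the $\pi$-property. If $L^1(\bT)/L^1_S$ had the $\pi$-property, then so would $C_E^*$. By Lemma \ref{2known} (2), so would $C_E$, contrary to Theorem \ref{M3}.
\end{proof}

\end{document}
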